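\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\def\labelenumi{\rm(\roman{enumi})}
\begin{document}
\title[Maps of quadratic growth and of finite order]{Non-degenerate meromorphic maps from $\C^n$ of quadratic growth and of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact K\"ahler manifold without rational curves which admits a non-degenerate map from $\C^m$ with characteristic function $O(r^2)$ is covered by a torus. For almost every K3 surface, all non-degenerate maps have order at least $8/3$. In positive Kodaira dimension, a map of finite order forces the base of the Iitaka fibration to be unirational, and we find a sharp lower bound for the order.
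\end{abstract}
\maketitle

\section{Introduction/Summary}

Our main result is a rigidity theorem for maps of critical growth. The characteristic function $T_f$ and the order $\rho_f$ are recalled in the next section.

\begin{theorem}\label{A}
Let $X$ be a compact K\"ahler manifold without rational curves, and let $f:\C^m\dasharrow X$ be a non-degenerate meromorphic map with $T_f(r)=O(r^2)$.

Then $X$ is a finite \'etale quotient of a complex torus, and $f$ lifts to an affine map into this torus.
\end{theorem}

Campana and Winkelmann \cite{CW} proved that $\rho_f<2$ forces $X$ to be rationally connected. They observed that tori make the bound optimal. Theorem~\ref{A} says that, in the absence of rational curves, tori are the only source of quadratic growth. They also introduced the following bimeromorphic invariant.

\begin{definition}
$\rho(X)\in[0,+\infty]$ is the infimum of the orders of all non-degenerate meromorphic maps $\C^m\dasharrow X$, $m\ge\dim X$.
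\end{definition}

Noguchi and Winkelmann \cite{NW} obtained $\rho(X)\ge2$ from a holomorphic tensor. Campana and P\u aun \cite{CP} proved
\begin{equation}\label{CP}
\rho(X)\ge\frac{2n}{n-\nu}
\end{equation}
when $K_X$ is pseudoeffective of numerical dimension $\nu$, where $n=\dim X$. None of these bounds distinguishes a K3 surface from a torus. Nor does the mere existence of non-degenerate maps, since all K3 surfaces are now known to be Oka \cite{OAI}, as are all rationally connected manifolds \cite{ADGWX}. The obstruction behind Theorem~\ref{A} is holonomy, and it does make this distinction.

Kummer surfaces show that rational curves cannot simply be allowed in Theorem~\ref{A}. For surfaces of algebraic dimension zero we can treat them as well.

\begin{theorem}\label{B}
A compact K\"ahler surface without non-constant meromorphic functions admits a non-degenerate meromorphic map from some $\C^m$ with $T_f(r)=O(r^2)$ if and only if it is bimeromorphic to the quotient of a torus by a finite group.
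\end{theorem}

An arithmetic condition on the periods raises the exponent itself. Call an irreducible holomorphic symplectic manifold $(X,\sigma)$ \emph{Diophantine} if there are $c,k>0$ such that
\[
\Big|\int_\xi\sigma\Big|\ge c\,\|\xi\|^{-k}\qquad\text{for all }0\ne\xi\in H_2(X,\Z)/\text{torsion}.
\]

\begin{theorem}\label{C}
If $X$ is Diophantine, of dimension $n$, then
\[
\rho(X)\ge\frac{4n}{2n-1}.
\]
This applies to almost every member of the Kuranishi family of any irreducible holomorphic symplectic manifold. In particular $\rho(X)\ge 8/3$ for almost every K3 surface.
\end{theorem}

By comparison, $\rho=2$ for Kummer surfaces, and $\rho\le4$ for elliptic K3 surfaces with a section (Example~\ref{ex3}).

The last result concerns positive Kodaira dimension $\kappa=\kappa(X)$. Put $\vol(X)=\limsup_l\,\kappa!\,h^0(X,lK_X)/l^\kappa$. This number is positive.

\begin{theorem}\label{D}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with $\kappa\ge1$ and $\rho(X)<+\infty$. Then the base of the Iitaka fibration of $X$ is unirational, and
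\[
(n-\kappa)\,\rho(X)\ge 2\big(n+\vol(X)^{1/\kappa}\big).
\]
Equality occurs for every pair $0<\kappa<n$.
\end{theorem}

Hence \eqref{CP} is never an equality when $\nu=\kappa\ge1$. This answers Question~6 of \cite{CW} for such manifolds. Question~2 of \cite{CW} asks whether a manifold dominated by $\C^m$ is also dominated in finite order. The answer is no, and the failure detects unirationality.

\begin{corollary}\label{E}
Over every projective manifold $Y$ there is an elliptic fibration $X\to Y$, with $X$ projective, such that:
\begin{enumerate}
\item $X$ admits a non-degenerate meromorphic map from some $\C^m$ if and only if $Y$ does;
\item $\rho(X)<+\infty$ if and only if $Y$ is unirational.
\end{enumerate}
\end{corollary}

An elliptic curve $Y$ gives a counterexample to Question~2. For $Y$ rationally connected, (i) holds by \cite{ADGWX}, so Question~2 for $X$ is equivalent to the unirationality of $Y$.

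The proofs of Theorems \ref{A}--\ref{C} apply the Chern--Lu formula \cite{Lu} to the local inverses of $f$ and compare a volume with a boundary term. Comparisons of this kind also give the known restrictions on quasiregularly elliptic manifolds \cite{BH,Pr}, but those need bounded distortion, and $T_f$ gives no such bound. Our substitute is to cut off where a potential of $f^*\omega$ is very negative. On the remaining region, $\log|Df|$ is controlled by the rational curves of $X$. The proof of Theorem~\ref{D} is easier, and refines the use of Yau's theorem in \cite{CP}.

We do not decide whether $\rho(X)$ is finite for a general K3 surface. We obtain no new lower bound for projective K3 surfaces, and we do not decide whether rationally connected manifolds are unirational.

\section{Characteristic function and potentials}

Manifolds are connected. We write $dd^c=i\partial\bar\partial$ and $\alpha=dd^c|z|^2$, and $B_r\subset\C^m$ is the ball of radius $r$ about $0$. The letters $c,C$ denote positive constants which may change from line to line. For a closed $(1,1)$-current $\Theta$ of order zero, put
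\[
T(r,\Theta)=\int_1^r\frac{dt}{t^{2m-1}}\int_{B_t}\Theta\wedge\alpha^{m-1}.
\]
If $u$ is a difference of plurisubharmonic functions and $M(u,r)$ is its mean on $\partial B_r$, Jensen's formula reads
\begin{equation}\label{jensen}
T(r,dd^cu)=c_m\big(M(u,r)-M(u,1)\big).
\end{equation}
If $\Theta\ge0$ and $r\ge1$, then
\begin{equation}\label{mass}
\int_{B_r}\Theta\wedge\alpha^{m-1}\le Cr^{2m-2}\,T(2r,\Theta).
\end{equation}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. A meromorphic map $f:\C^m\dasharrow X$ is \emph{non-degenerate} if it has rank $n$ somewhere. We set
\[
T_f(r)=T(r,f^*\omega),\qquad \rho_f=\limsup_{r\to\infty}\frac{\log T_f(r)}{\log r}.
\]
The order depends neither on $\omega$, nor on the origin, nor on the bimeromorphic model of $X$ (see \cite{CW}). If $X$ has no rational curves, then $f$ is holomorphic, by resolution of indeterminacies.

\begin{lemma}\label{restrict}
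If $f$ is non-degenerate, there is an affine $n$-plane $L\subset\C^m$ such that $f|_L$ is non-degenerate and $\rho_{f|_L}\le\rho_f$. If $T_f(r)=O(r^2)$, one can also arrange that $\liminf T_{f|_L}(r)/r^2<+\infty$.
\end{lemma}

\begin{proof}
Place the origin at a point where $f$ is holomorphic of rank $n$. Then $f|_L$ is non-degenerate for almost every linear $n$-plane $L$. Write $f^*\omega=dd^cu$. The mean of $u$ on a sphere is the average of the means of the functions $u|_L$. By \eqref{jensen},
\[
\int T_{f|_L}(r)\,dL\le C\,T_f(r).
\]
For $\lambda>\rho_f$, the series $\sum_k2^{-k\lambda}T_{f|_L}(2^k)$ therefore converges for almost every $L$. The last assertion follows from Fatou's lemma.
\end{proof}

The next two lemmas are classical.

\begin{lemma}\label{potential}
Let $\Theta\ne0$ be a closed positive $(1,1)$-current on $\C^n$, and let $R\ge1$. There is a plurisubharmonic function $v\le0$ on $B_{2R}$ with
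\[
dd^cv=\Theta,\qquad \int_{B_{2R}}|v|\,\alpha^n\le C R^{2n}\,T(8R,\Theta),
\]
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
By \eqref{mass} and scaling, it suffices to work with $R=1$ and bound $v$ by the mass of $\Theta$ on $B_4$. Consider the Fr\'echet space of real $L^1_{loc}$ functions on $B_4$ whose $dd^c$ has order zero. The operator $dd^c$ maps it onto the Fr\'echet space of real closed $(1,1)$-currents of order zero. The open mapping theorem gives a potential whose $L^1(B_3)$-norm is at most a constant times the mass. The sub-mean value inequality bounds it from above on $B_2$. Subtract this bound.
\end{proof}

Let $m=n$. For $s\in H^0(X,lK_X)$ write
\[
f^*s=J_s\,(dz_1\wedge\dots\wedge dz_n)^{\otimes l}.
\]
By Hartogs' theorem, $J_s$ is an entire function.

\begin{lemma}\label{poly}
For $r\ge1$ we have $\sup_{B_r}|J_s|^{2/(ln)}\le C r^{-2}T_f(4r)$.

In particular, if $\rho_f<+\infty$, then $J_s$ is a polynomial of degree at most $ln(\rho_f-2)/2$. If $\liminf T_f(r)/r^2<+\infty$, then $J_s$ is constant.
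\end{lemma}

\begin{proof}
We have $|J_s|^{2/l}\alpha^n\le Cf^*\omega^n$. The inequality of arithmetic and geometric means gives
\[
|J_s|^{2/(ln)}\alpha^n\le Cf^*\omega\wedge\alpha^{n-1}.
\]
The function on the left is plurisubharmonic. Apply the sub-mean value inequality on balls of radius $r$, and then \eqref{mass}.
\end{proof}

\section{Holomorphic discs and rational curves}

Let $Z$ be a compact complex space with a hermitian metric. For a map $\gamma$ to $Z$, holomorphic near the closed unit disc, let $a_\gamma(t)$ be the area of its restriction to $\{|\zeta|\le t\}$. Define
\[
\Phi_Z(\Lambda)=\sup\Big\{\log^+|\gamma'(0)|\ :\ \int_0^1a_\gamma(t)\,\frac{dt}t\le\Lambda\Big\}.
\]
Near a rational curve this function grows linearly in $\Lambda$. We need it to grow more slowly.

\begin{lemma}\label{small}
If $Z$ contains no rational curve, then $\Phi_Z$ is finite and $\Phi_Z(\Lambda)=o(\Lambda)$.
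\end{lemma}

\begin{proof}
For each $A$ there is $N_A$ such that $|\gamma'(0)|\ge e^{N_A}$ implies $a_\gamma(1)\ge A$. Otherwise Brody's reparametrization lemma would give a non-constant entire curve of finite area. By Bishop's theorem it would extend to a rational curve.

Let $N=\log|\gamma'(0)|\ge N_A$. Applying the above to $\zeta\mapsto\gamma(t\zeta)$ gives $a_\gamma(t)\ge A$ for $e^{N_A-N}\le t\le1$. Hence $\Lambda\ge A(N-N_A)$. So $\Phi_Z(\Lambda)\le\Lambda/A+N_A$ for every $A$.
\end{proof}

A Diophantine manifold contains no compact curve, since $\sigma$ vanishes on curves. The next lemma makes this quantitative.

\begin{lemma}\label{dioph}
If $X$ is Diophantine, then $\Phi_X(\Lambda)\le C\sqrt{\Lambda\log\Lambda}$ for $\Lambda\ge2$.
\end{lemma}

\begin{proof}
We use two standard estimates \cite[Lemmas 4.3.1 and 4.7.3]{MS}. There is $\hbar>0$ such that:
\begin{enumerate}
\item if $a_\gamma(t)\le\hbar$, then $t|\gamma'(0)|\le C$;
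\item if $a_\gamma(e^{s+L})-a_\gamma(e^s)\le\hbar$ and $L$ is large, then the image of the circle $|\zeta|=e^{s+L/2}$ has length $\ell\le Ce^{-cL}$.
\end{enumerate}
Let $N=\log|\gamma'(0)|$ be large, and put $A=a_\gamma(e^{-N/2})$. Then $AN/2\le\Lambda$. By (i), $a_\gamma(e^s)>\hbar$ on an interval $I=[-N+C,-N/2]$.

Cut $I$ into $\lfloor A/\hbar\rfloor+1$ equal pieces, of length $L$. On one piece the area increases by at most $\hbar$. Suppose $L$ is large. Take the loop given by (ii), and fill it by a disc of area $O(\ell^2)$ in a coordinate ball. Together with the holomorphic disc bounded by the loop, this forms an integral cycle $\xi$. We have
\[
\int_\xi\omega\ge\hbar-C\ell^2>0,\qquad \|\xi\|\le C(1+A),\qquad \Big|\int_\xi\sigma\Big|\le C\ell^2,
\]
the last because $\gamma^*\sigma=0$. Thus $\xi$ is not torsion, and the Diophantine condition gives $e^{-2cL}\ge c(1+A)^{-k}$.

So in all cases $L\le C\log(2+A)$. Consequently
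\[
N\le C(1+A)\log(2+A)\le C(1+\Lambda/N)\log\Lambda ,
\]
which gives the claim.
\end{proof}

\begin{lemma}\label{ae}
Almost every member of the Kuranishi family of an irreducible holomorphic symplectic manifold is Diophantine.
\end{lemma}

\begin{proof}
Choose symplectic forms $\sigma_t$ depending holomorphically on the parameter, and put $h_\xi(t)=\int_\xi\sigma_t$. By the local Torelli theorem \cite{Be}, the periods fill an open subset of a smooth quadric. So the functions $h_\xi$, for $\xi\in H_2(X,\R)$ with $\|\xi\|=1$, form a compact family of holomorphic functions, none identically zero.

On a relatively compact ball we therefore have $\int|h_\xi|^{-\eta}\le C$, with $\eta>0$ and $C$ independent of $\xi$. For an integral class $\xi\neq0$, the set $\{|h_\xi|<\|\xi\|^{-k}\}$ then has measure at most $C\|\xi\|^{-(k+1)\eta}$. These measures are summable for large $k$, and the Borel--Cantelli lemma applies.
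\end{proof}

\section{Holonomy}

In this section $(X,\omega)$ is a compact Ricci-flat K\"ahler manifold, or orbifold, of dimension $n\ge2$. We assume that its holonomy algebra acts irreducibly on the holomorphic tangent space.

Let $f:Y\to X_{reg}$ be any local biholomorphism, and give $Y$ the metric $f^*\omega$. This metric need not be complete. Put $E=(\Omega^1_Y)^{\oplus n}$.

\begin{proposition}\label{gap}
There is a constant $C$, depending only on $X$, with the following property. For every smooth field $P$ of rank one orthogonal projections of $E$, and every real $\chi\in C_c^\infty(Y)$,
\[
\int_Y\chi^2\le C\int_Y\big(\chi^2|\nabla P|^2+|\nabla\chi|^2\big).
\]
\end{proposition}

\begin{proof}
Write $\End_0$ for trace-free endomorphisms. There is a parallel orthogonal splitting
\[
\End E=V\oplus\big(\mathrm{Id}\otimes\End\C^n\big),\qquad V=\End_0(\Omega^1)\otimes\End\C^n .
\]
The second component of $P$ is $\frac1n\mathrm{Id}\otimes Q$, where $Q\ge0$ has trace $1$. Its squared norm is at most $1/n$. So the first component $P_1$ satisfies $|P_1|^2\ge1/2$. It now suffices to prove the $L^2$ estimate
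\begin{equation}\label{poinc}
\|u\|\le C\|\nabla u\|
\end{equation}
for compactly supported sections $u$ of $V$ over $Y$, and to take $u=\chi P_1$.

We use commutators, as in Kohn's proof of subelliptic estimates. Consider smooth bundle maps $A$ on $X$ from $V$ to a tensor bundle. Call $A$ \emph{negligible} if, for each $\delta>0$,
\[
\|Au\|\le\delta\|u\|+C_\delta\|\nabla u\|
\]
holds with $C_\delta$ independent of $Y$ and $u$.

The curvature $\mathcal R$ of $V$ is negligible, because
\[
\|\mathcal Ru\|^2=\langle\nabla u,\,d_\nabla^*(\mathcal Ru)\rangle\le C\|\nabla u\|\big(\|u\|+\|\nabla u\|\big).
\]
If $A$ is negligible, so is $\nabla A$. Indeed $(\nabla A)u=\nabla(Au)-A\nabla u$, and an integration by parts gives
\[
\|(\nabla A)u\|^2\le C\|Au\|\big(\|u\|+\|\nabla u\|\big)+C\|u\|\,\|\nabla u\|.
\]
Hence every $\nabla^k\mathcal R$ is negligible.

An Einstein metric is real analytic. By Nijenhuis' theorem, the curvature and its covariant derivatives therefore span the holonomy algebra at every point \cite[II.10, III.9]{KN}. On an orbifold this holds in the uniformizing charts. By Schur's lemma the holonomy algebra annihilates no non-zero vector of $V$. Compactness gives $k_0$ and $c$ with
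\[
\sum_{k\le k_0}|(\nabla^k\mathcal R)u|\ge c|u|
\]
pointwise. Taking $\delta$ small yields \eqref{poinc}.
\end{proof}

\section{The results without rational curves}

Both Theorem~\ref{A} and Theorem~\ref{C} follow from one inequality.

\begin{proposition}\label{main}
Let $X$ be a manifold as in the previous section, without rational curves, and let $s_0$ be a nowhere vanishing holomorphic $n$-form on $X$. Let $f:\C^n\to X$ be holomorphic, with $J_{s_0}$ a non-zero constant. Then for $R\ge1$ and $\tau=T_f(8R)$,
\[
R^{2n}\le C\,\tau^{n-1}\big(1+\Phi_X(C\tau)\big).
\]
\end{proposition}

\begin{proof}
The map $f$ is a local biholomorphism. We write $\omega$ for $f^*\omega$, and take norms, gradients and volumes on $\C^n$ with respect to it. Ricci-flatness gives $\omega^n=c\,\alpha^n$. The inequality of arithmetic and geometric means then gives
\begin{equation}\label{tau}
\tau\ge cR^2.
\end{equation}

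\emph{Step 1: the Chern--Lu formula.}
Consider the holomorphic section $e=(dz_1,\dots,dz_n)$ of $E$. Let $P$ be the orthogonal projection onto $\C e$. The curvature of $E$ has zero trace with respect to $\omega$. Hence $\varphi=\log|e|^2+C$ satisfies
\begin{equation}\label{bochner}
dd^c\varphi\wedge\omega^{n-1}=c\,\frac{|(1-P)\nabla e|^2}{|e|^2}\,\omega^n=c'\,|\nabla P|^2\,\omega^n .
\end{equation}
If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $\omega$ with respect to $\alpha$, then $|e|^2$ is a constant multiple of $\sum\lambda_j^{-1}$. The product of the $\lambda_j$ is constant. So we can choose the additive constant such that
\begin{equation}\label{phi}
0\le\varphi\le C+C\log^+|Df|,
\end{equation}
where $|Df|$ is measured from the euclidean metric to $\omega$.

\emph{Step 2: a cut-off function.}
Let $v\le0$ be the potential of $\omega$ on $B_{2R}$ given by Lemma~\ref{potential}. By Chebyshev's inequality there is $M$, independent of $R$, such that $v\ge-M\tau/4$ on at least half of $B_{R/3}$. Put
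\[
\psi=\frac v\tau-2M\frac{|z|^2}{R^2},\qquad U=\{\psi>-M\},\qquad \chi=h(\psi).
\]
Here $h$ is a fixed smooth non-decreasing function, equal to $0$ on $(-\infty,-3M/4]$ and to $1$ on $[-M/2,\infty)$.

The set $U$ is relatively compact in $B_R$, and $v>-M\tau$ on $U$. Moreover $\chi=1$ on at least half of $B_{R/3}$. Therefore
\begin{equation}\label{vol}
\int\chi^2\ge cR^{2n}.
\end{equation}

The function $\max(v,-M\tau)$ is plurisubharmonic on $B_{2R}$, is bounded by $M\tau$ in absolute value, and equals $v$ on $U$. The Chern--Levine--Nirenberg inequality \cite{BT} gives
\[
\int_U\alpha\wedge\omega^{n-1}\le CR^2\tau^{n-1}.
\]
We have $-dd^c\psi\le2MR^{-2}\alpha$, and $0\le\psi+M\le M$ on $U$. Integration by parts gives
\begin{equation}\label{energy}
\int_Ud\psi\wedge d^c\psi\wedge\omega^{n-1}
=-\int_U(\psi+M)\,dd^c\psi\wedge\omega^{n-1}\le C\tau^{n-1}.
\end{equation}
In particular $\int|\nabla\chi|^2\le C\tau^{n-1}$.

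\emph{Step 3: the derivative on $U$.}
Let $p\in U$ and let $w\in\C^n$ be a euclidean unit vector. The points $p+R\zeta w$, $|\zeta|\le1$, lie in $B_{2R}$, where $v\le0$. For the disc $\gamma(\zeta)=f(p+R\zeta w)$, Jensen's formula gives
\[
\int_0^1a_\gamma(t)\,\frac{dt}t\le C|v(p)|\le C\tau .
\]
Hence $\log^+(R\,|Df_p(w)|)\le\Phi_X(C\tau)$. By \eqref{phi},
\begin{equation}\label{sup}
\sup_U\varphi\le C\big(1+\Phi_X(C\tau)\big).
\end{equation}

\emph{Step 4: conclusion.}
Since $h^2$ is non-decreasing and $dd^c\psi\le\omega/\tau$, we have on $U$
\[
dd^c(\chi^2)\le C\big(\tau^{-1}\omega+d\psi\wedge d^c\psi\big).
\]
Multiply \eqref{bochner} by $\chi^2$, integrate by parts, and use $\varphi\ge0$. With \eqref{energy} and \eqref{tau} we obtain
\begin{align*}
c'\int\chi^2|\nabla P|^2\,\omega^n
&=\int\varphi\,dd^c(\chi^2)\wedge\omega^{n-1}\\
&\le C\big(\tau^{-1}R^{2n}+\tau^{n-1}\big)\sup_U\varphi
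\ \le\ C\tau^{n-1}\sup_U\varphi .
\end{align*}
Insert this in Proposition~\ref{gap}, and use \eqref{vol} and \eqref{sup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
A compact K\"ahler manifold which is not uniruled has pseudoeffective canonical bundle \cite{Ou}. If this bundle is not nef, there is a rational curve, by \cite[Theorem 1.3]{CH} combined with \cite{Ou}. So $K_X$ is nef. By Lemma~\ref{restrict} and \eqref{CP}, its numerical dimension is zero. Hence $c_1(X)=0$ in $H^2(X,\R)$.

By the decomposition theorem \cite{Ya,Be}, a finite \'etale cover of $X$ is a product $A\times\prod_jX_j$. Here $A$ is a torus, and each $X_j$ is simply connected, of dimension $n_j\ge2$, with a Ricci-flat metric of holonomy $SU(n_j)$ or $Sp(n_j/2)$. The map $f$ is holomorphic and lifts to this cover.

Suppose that a factor $X_j$ occurs. It contains no rational curve. Project to $X_j$ and apply Lemma~\ref{restrict}. We get a non-degenerate map $g:\C^{n_j}\to X_j$ and radii $R\to\infty$ with $T_g(8R)=O(R^2)$. By Lemma~\ref{poly} its Jacobian is a non-zero constant. Proposition~\ref{main} and Lemma~\ref{small} give
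\[
R^{2n_j}\le CR^{2n_j-2}\cdot o(R^2),
\]
which is absurd.

So the cover is the torus $A$, and $f$ lifts to an entire map $F:\C^m\to\C^n$. By \eqref{mass}, the means of $|DF|^2$ over large balls are bounded. Thus $DF$ is bounded, and $F$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose $\rho(X)<4n/(2n-1)$. By Lemma~\ref{restrict} there is a non-degenerate $f:\C^n\to X$ with $\rho_f<4n/(2n-1)$. It is holomorphic, since $X$ contains no curve. By Lemma~\ref{poly} its Jacobian is a polynomial of degree less than $n/(2n-1)$, hence a constant.

The holonomy of a Ricci-flat metric on $X$ is $Sp(n/2)$. Proposition~\ref{main} and Lemma~\ref{dioph} give, for large $R$,
\[
R^{2n}\le C\,T_f(8R)^{\,n-1/2}\sqrt{\log T_f(8R)} .
\]
So $(n-\frac12)\rho_f\ge2n$, a contradiction. The remaining assertion is Lemma~\ref{ae}.
\end{proof}

\section{Surfaces without meromorphic functions}

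\begin{proof}[Proof of Theorem~\ref{B}]
Suppose $X$ is bimeromorphic to $A/G$ with $A$ a torus. The composite $f:\C^2\to A\dasharrow X$ pulls $\omega$ back to a periodic current, so $T_f(r)=O(r^2)$.

For the converse we may assume that $X$ is minimal. It is then a torus or a K3 surface, and only the second case needs an argument. The curves of $X$ form finitely many ADE configurations. Contracting them gives an orbifold $\bar X$ without curves, which carries a Ricci-flat K\"ahler orbifold metric $\bar\omega$ \cite{Ko}.

If $\bar\omega$ is flat, then $\bar X$ is a finite quotient of a torus, by Bieberbach's theorem. Suppose it is not flat. Its holonomy algebra is then $\mathfrak{su}(2)$, since a reducible Ricci-flat K\"ahler surface is flat. We adapt the proof of Proposition~\ref{main} to reach a contradiction.

By Lemma~\ref{restrict} we may take $m=2$ and $\liminf T_f(r)/r^2<+\infty$. The Jacobian is then constant. The induced map $\bar f:\C^2\to\bar X$ is holomorphic, and is a local biholomorphism on $Y=\bar f^{-1}(\bar X_{reg})$.

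The current $\Theta=\bar f^*\bar\omega$ has continuous local potentials. By \eqref{jensen}, $T(r,\Theta)\le CT_f(r)+C$. So there are radii $R\to\infty$ for which $\tau=T(8R,\Theta)$ is comparable to $R^2$.

Define $\varphi$ and $P$ on $Y$, and $v,\psi,U,\chi$ on $B_{2R}$, as before. Step~1 is valid on $Y$. Step~2 is valid for continuous potentials, by \cite{BT}. It gives
\[
cR^4\le\int_Y\chi^2\le CR^4,\qquad \int_{U\cap Y}|\nabla\psi|^2\le CR^2 .
\]

It remains to cut off near the singular points. Let $\delta=1/R$, and let $W$ be the $2\delta$-neighbourhood of the singular set. Choose a smooth $\eta:\bar X\to[0,1]$ which vanishes on the $\delta$-neighbourhood, equals $1$ outside $W$, and satisfies $|\nabla\eta|^2+|dd^c\eta|\le C\delta^{-2}$. Then $\tilde\chi=\chi\cdot(\eta\circ\bar f)$ belongs to $C^\infty_c(Y)$.

Fix a hermitian metric $\omega_0$ on the complex space $\bar X$, and use it to define $\Phi_{\bar X}$. We have $\omega_0\le C\bar\omega$ everywhere, and $\bar\omega\le C\delta^{-C}\omega_0$ on the support of $\eta$. Step~3 and Lemma~\ref{small} therefore give, on the support of $\tilde\chi$,
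\[
\varphi\le C\big(1+\Phi_{\bar X}(C\tau)+\log R\big)=o(R^2).
\]

Next we bound the volume lying over $W$. Define $G\ge0$ on $\bar X_{reg}$ by
\[
G(x)^2=\sum_{\bar f(z)=x}\chi(z)^2 .
\]
The sum is locally finite. By the Cauchy--Schwarz inequality, $\|\nabla G\|^2_{L^2}\le\int_Y|\nabla\chi|^2\le CR^2$. Also $\|G\|_{L^2}^2\le CR^4$. Points are removable for $W^{1,2}$ in real dimension four. So the Sobolev--Poincar\'e inequality on $\bar X$ bounds $G$ minus its mean in $L^4$ by $C\|\nabla G\|_{L^2}$. Since $W$ has volume $O(\delta^4)$, H\"older's inequality gives
\[
\int_{Y\cap\bar f^{-1}(W)}\chi^2=\int_WG^2\le C\delta^2\|\nabla G\|_{L^2}^2+C\delta^4\|G\|_{L^2}^2\le C .
\]

The terms containing derivatives of $\eta$ are therefore $O(\delta^{-2}+R^2)=O(R^2)$. Step~4, applied with $\tilde\chi$, now yields
\[
\int\tilde\chi^2\ge cR^4-C,\qquad \int|\nabla\tilde\chi|^2=O(R^2),\qquad \int\tilde\chi^2|\nabla P|^2=o(R^4).
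\]
This contradicts Proposition~\ref{gap}.
\end{proof}

\section{The Iitaka fibration}

\begin{proof}[Proof of Theorem~\ref{D}, except for the equality cases]
By Lemma~\ref{restrict} it suffices to consider a non-degenerate $f:\C^n\dasharrow X$ of finite order.

\emph{Unirationality.}
Let $g=[s_0:\dots:s_N]$ be a pluricanonical map, of degree $l_0$, which defines the Iitaka fibration. Let $Y$ be its image. By Lemma~\ref{poly},
\[
g\circ f=[J_{s_0}:\dots:J_{s_N}]
\]
is a rational map. It dominates $Y$, so $Y$ is unirational.

\emph{Degrees of the Jacobians.}
Let $d_l$ be the maximal degree of $J_s$ for $0\neq s\in H^0(X,lK_X)$. Choose an affine $\kappa$-plane $L\subset\C^n$ on which $J_{s_0}\not\equiv0$ and $g\circ f$ has rank $\kappa$.

We claim that $J_s|_L\not\equiv0$ for $s\ne0$. The function $u=s^{l_0}/s_0^{\,l}$ is algebraic over $\C(Y)$. It therefore satisfies an equation $\sum_ib_iu^i=0$, where the $b_i$ are regular on $Y\cap\{s_0\ne0\}$ and $b_0\ne0$. If $J_s$ vanished on $L$, so would $b_0\circ g\circ f$. This is impossible, since $L$ dominates $Y$.

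It follows that $h^0(X,lK_X)\le\binom{d_l+\kappa}{\kappa}$, and hence
\begin{equation}\label{deg}
\limsup_l d_l/l\ge\vol(X)^{1/\kappa}.
\end{equation}

\emph{The growth estimate.}
After blowing up $X$ we may assume that $g$ is holomorphic. Let $\beta$ be the pull-back of the Fubini--Study form by $g$. Since $g\circ f$ is rational, $T(r,f^*\beta)=O(\log r)$.

For $0<\varepsilon\le1$, Yau's theorem \cite{Ya} gives K\"ahler forms
\[
\omega_\varepsilon=\beta+\varepsilon\omega+dd^c\phi_\varepsilon,\qquad \sup\phi_\varepsilon=0,\qquad \omega_\varepsilon^n=c_\varepsilon\,\omega^n .
\]
Here $c_\varepsilon\ge c\,\varepsilon^{n-\kappa}$, because $\int_X\beta^\kappa\wedge\omega^{n-\kappa}>0$.

Fix $s\in H^0(X,lK_X)$ with $\deg J_s=d_l$. As in Lemma~\ref{poly},
\[
f^*\omega_\varepsilon\wedge\alpha^{n-1}\ge c\,\varepsilon^{(n-\kappa)/n}\,|J_s|^{2/(ln)}\alpha^n .
\]
Integrating, we get for $r\ge r_0$
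\begin{equation}\label{lower}
T(r,f^*\omega_\varepsilon)\ge c\,\varepsilon^{(n-\kappa)/n}\,r^{2+2d_l/(ln)},
\end{equation}
with $c$ and $r_0$ independent of $\varepsilon$.

For an upper bound, note that $dd^c\phi_\varepsilon\ge-C\omega$. So the $\phi_\varepsilon$ are bounded in $L^1(X)$. Write $f^*\omega=dd^cu$. The functions $\phi_\varepsilon\circ f+Cu$ are plurisubharmonic on $\C^n$ and locally uniformly bounded above. They are bounded in $L^1$ on a small ball on which $f$ is biholomorphic, and hence in $L^1_{loc}(\C^n)$. It follows that $M(\phi_\varepsilon\circ f,1)\ge-C$. Since $\phi_\varepsilon\le0$, formula \eqref{jensen} gives
\[
T(r,f^*\omega_\varepsilon)\le C\log r+\varepsilon\,T_f(r)+C .
\]

Take $\varepsilon=1/T_f(r)$ and compare with \eqref{lower}. We obtain
\[
(n-\kappa)\rho_f\ge2n+2d_l/l .
\]
Now use \eqref{deg}.
\end{proof}

\section{Examples}

The maps below are fibrewise exponential maps, which Buzzard and Lu \cite{BL} used to dominate elliptic surfaces. We only have to keep track of their order. For a projective target, the order of a non-degenerate map is at most the largest order of the pull-backs of a transcendence basis of the function field.

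Let $Y\subset\P^N$ be a projective manifold with hyperplane class $H$. Choose forms $D_1,\dots,D_q$ of degrees $2a_1,\dots,2a_q$, which cut out smooth divisors on $Y$ with normal crossings. Put $p(x)=4x^3-4x$, and let $\wp$ be the corresponding Weierstrass function. Let $W\to Y\times(\P^1)^q$ be the $(\Z/2)^q$-cover defined by
\[
y_j^2=D_j\cdot p(x_j),\qquad 1\le j\le q,
\]
and let $X$ be a resolution of $W$.

Locally $W$ is a product of a manifold and $A_1$-singularities, so it has canonical singularities. Its canonical bundle is the pull-back of $K_Y+(\sum a_j)H$. The non-trivial eigensheaves of the cover have negative degree on some factor $\P^1$. Hence
\begin{equation}\label{pluri}
H^0(X,lK_X)=H^0\Big(Y,\ l\big(K_Y+(\textstyle\sum_ja_j)H\big)\Big).
\end{equation}

Let $[G]:\C^m\dasharrow Y$ be non-degenerate, with $G:\C^m\to\C^{N+1}$ entire. Put $\delta_j=\sqrt{D_j(G(z))}$. Since $\wp$ is even, the formulas
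\begin{equation}\label{map}
x_j=\wp(w_j\delta_j),\qquad y_j=\delta_j\,\wp'(w_j\delta_j)
\end{equation}
do not depend on the sign of $\delta_j$. They define a non-degenerate meromorphic map $\C^m\times\C^q\dasharrow X$.

The function $\wp(\sqrt\xi)$ is a quotient of entire functions of order one in $\xi$. So if $G$ is polynomial, $x_j$ has order at most the degree of the polynomial $w_j^2D_j(G(z))$.

\begin{proof}[Proof of Corollary~\ref{E}]
Take $q=1$, and choose $a_1$ so that $K_Y+a_1H$ is ample. By \eqref{pluri}, $X\to Y$ is the Iitaka fibration. Formula \eqref{map} proves (i). It also shows that $\rho(X)<+\infty$ when $Y$ is unirational. The converse is contained in Theorem~\ref{D}.
\end{proof}

\begin{example}[Equality in Theorem~\ref{D}]
Let $Y=\P^\kappa$ and $q=n-\kappa$. Take $a_1=a+1$ and $a_2=\dots=a_q=a$, with $qa>\kappa$. By \eqref{pluri}, $\kappa(X)=\kappa$ and $\vol(X)^{1/\kappa}=qa-\kappa$. Theorem~\ref{D} gives $\rho(X)\ge2a+2$.

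In \eqref{map} take $G$ to be the identity of $\C^{\kappa+1}$, and fix $w_1=1$. The resulting map from $\C^{\kappa+1}\times\C^{q-1}=\C^n$ is still non-degenerate, because $x_1$ varies along the lines through $0\in\C^{\kappa+1}$. Every polynomial $w_j^2D_j(z)$ has degree $2a+2$. Hence $\rho(X)=2a+2$. This completes the proof of Theorem~\ref{D}.
\end{example}

\begin{example}\label{ex3}
Let $X\to\P^1$ be a minimal elliptic surface with a section, and let $k=\chi(\O_X)\ge2$. Its Weierstrass equation is $y^2=4x^3-Ax-B$, where $A,B$ are binary forms of degrees $4k,6k$. The function $x=\wp(1;A(z),B(z))$, together with $\wp'$, defines a non-degenerate map $\C^2\dasharrow X$ lying over $z\mapsto[z]$.

The Weierstrass sigma function $\varsigma(u;g_2,g_3)$ is entire in all three variables. With $t=z_1/z_0$, homogeneity gives
\[
\varsigma\big(1;A(z),B(z)\big)=z_0^{-k}\,\varsigma\big(z_0^k;A(1,t),B(1,t)\big).
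\]
On a circle in the $t$-plane avoiding the singular fibres, we have $\log|\varsigma(u;A(1,t),B(1,t))|\le C(1+|u|^2)$. By the maximum principle the same bound holds inside the circle. The $u$-derivatives of $\varsigma$ satisfy similar bounds, and the other chart of $\P^1$ is treated in the same way. So the map has order at most $2k$.

Thus $\rho(X)\le4$ if $X$ is a K3 surface. For $k\ge3$ we have $\vol(X)=k-2$, and Theorem~\ref{D} gives the exact value $\rho(X)=2\chi(\O_X)$.
\end{example}

\section{Questions}

1. Is $\rho(X)=+\infty$ for almost every K3 surface? Is at least $\rho(X)\ge4$?

2. Suppose that $X$ is not uniruled and admits a non-degenerate meromorphic map with $T_f(r)=O(r^2)$. Is $X$ meromorphically dominated by a torus? Theorems \ref{A} and \ref{B} are special cases. Projective K3 surfaces are the first case they leave open.

3. Can $T_f(r)=O(r^2)$ be weakened to $\rho_f=2$ in Theorem~\ref{A}? For irreducible holomorphic symplectic manifolds, this concerns only periods which are not Diophantine.

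\end{document}
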